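\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\mbb}{\mathbb}
\newcommand{\z}{\zeta}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\norm}[1]{\Vert#1\Vert}

\begin{document}
\title{Zeros of the Nevanlinna class on pseudoconvex domains of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\pagestyle{plain}

\begin{abstract}
By the theorem of Henkin and Skoda, the zeros of Nevanlinna functions on a strongly pseudoconvex domain are characterized by the Blaschke condition. We show that this theorem does not extend to all pseudoconvex domains of finite type. It holds in every dimension when the Levi corank is at most one, and for each $n \ge 3$ it fails on an explicit domain in $\mbb C^n$ with real algebraic boundary and Levi corank two. On that domain a part of a Nevanlinna zero set need not be a Nevanlinna zero set. The theorem also fails on a smoothly bounded pseudoconvex domain of infinite type in $\mbb C^2$.
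\end{abstract}

\maketitle

\section{Introduction}

\noindent One of the oldest facts of function theory is that the zeros of a function of bounded characteristic on the disc are subject to the Blaschke condition and to nothing else. To formulate its analogue in several variables, let $D = \{r<0\} \subset \mbb C^n$, $n \ge 2$, be a smoothly bounded domain with defining function $r$. Write $\delta = -r$, which is comparable to the distance $\delta_D$ to the boundary.
\begin{itemize}
\item The {\it Nevanlinna class} $\cN(D)$ consists of those $F \in \mathcal O(D)$ for which the surface integrals $\int_{\{\delta = t\}} \log^+ |F| \, d\sigma$ remain bounded as $t \to 0$.
\item An effective divisor $X$ in $D$ satisfies the {\it Blaschke condition} if
\begin{equation}\label{Bl}
\int_X \delta_D \, dA < \infty,
\end{equation}
where $dA$ is the $(2n-2)$-dimensional area, counted with multiplicity.
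\end{itemize}

\noindent By Green's formula, the divisor of a non-zero function in $\cN(D)$ satisfies (\ref{Bl}). Henkin \cite{He} and Skoda \cite{Sk} proved the converse on strongly pseudoconvex domains, subject to the obvious topological restriction. Their theorem was extended to complex ellipsoids by Bonami--Charpentier \cite{BC} and to pseudoconvex domains of finite type in $\mbb C^2$ by Chang--Nagel--Stein \cite{CNS}. Convex domains of finite type were treated by Bruna--Charpentier--Dupain \cite{BCD}, Cumenge \cite{Cu} and Diederich--Mazzilli \cite{DM}, and lineally convex ones by Charpentier--Dupain--Mounkaila \cite{CDM}. The question behind this line of work is whether the Henkin--Skoda theorem holds on every smoothly bounded pseudoconvex domain of finite type. As far as we know, it has remained open.

\medskip

We answer it in the negative, and show that two is the least Levi corank at which the theorem can fail. Our starting point is the method used by Balakumar--Mahajan--Verma \cite{BMV} to estimate invariant distances, which builds on Catlin \cite{Ca2}, Cho \cite{Cho1}, \cite{Cho2} and Herbort \cite{Her2}. One attaches to each point a polydisc of maximal size, which plays the role of a Kobayashi ball, and passes from such polydiscs to the whole domain by solving $\db$ with plurisubharmonic weights adapted to them.

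\medskip

\noindent We recall these polydiscs. As usual, $S \lesssim T$ means $S \le CT$ for a uniform constant $C$, and $S \approx T$ means $S \lesssim T \lesssim S$. A {\it Levi corank one domain} is a smoothly bounded pseudoconvex domain of finite type whose Levi form has at least $n-2$ positive eigenvalues at each boundary point. Let $D$ be such a domain and let $\eta \le 1/2$ be the reciprocal of its maximal type. Then $\pa D$ is covered by finitely many patches, and to each point $\z$ of a patch and each small $\ep>0$ are attached a polynomial automorphism $\Phi^\z$ of $\mbb C^n$ with $\Phi^\z(\z) = 0$ and a radius $\tau(\z,\ep)$. With $\Delta$ the unit disc, put
\begin{gather*}
\Psi_{\z,\ep}(w) = (\Phi^\z)^{-1}\big(\tau(\z,\ep) w_1, \ep^{1/2} w_2, \ldots, \ep^{1/2} w_{n-1}, \ep w_n\big),\\
Q(\z,\ep) = \Psi_{\z,\ep}(\Delta^n), \qquad \norm{Y}_{\z,\ep} = \big| d\Psi_{\z,\ep}(0)^{-1} Y \big|.
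\end{gather*}
The following facts are from \cite{Cho1}, \cite{Cho2} and \cite{TT}; see also Sections 1--3 and the appendix of \cite{BMV}. The constants in them are independent of $\z$ and $\ep$.
\begin{enumerate}
\item[(P1)] The maps $\Phi^\z$ and their inverses have bounded degrees and bounded coefficients. In particular their Jacobians are constants of modulus $\approx 1$. Also, $\ep^{1/2} \lesssim \tau(\z,\ep) \lesssim \ep^\eta$, and $K^\eta \le \tau(\z,K\ep)/\tau(\z,\ep) \le K^{1/2}$ for $K \ge 1$.
\item[(P2)] As $\ep \to 0$,
\[
\ep^{-1}\big(r \circ \Psi_{\z,\ep}(w) - r(\z)\big) = 2 \Re w_n + p_{\z,\ep}(w_1, \ldots, w_{n-1}) + o(1)
\]
in $C^1$ on bounded sets, uniformly in $\z$. Here $p_{\z,\ep}$ is a real polynomial with bounded degree and bounded coefficients.
\item[(P3)] If $z \in Q(\z,\ep)$, then $Q(z,\ep) \subset Q(\z,C\ep)$ and $Q(\z,\ep) \subset Q(z,C\ep)$.
\item[(P4)] The Carath\'eodory and Kobayashi metrics satisfy $C_D(\z,Y) \approx K_D(\z,Y) \approx \norm{Y}_{\z,\delta(\z)}$ for $\z \in D$ near $\pa D$.
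\end{enumerate}

\begin{thm}\label{thm1}
Let $D \subset \mbb C^n$ be a Levi corank one domain and let $X$ be the divisor of a holomorphic function on $D$. Then $X$ is the divisor of a function in $\cN(D)$ if and only if it satisfies the Blaschke condition.
\end{thm}

\noindent If $H^2(D, \mbb Z) = 0$, the theorem applies to every effective divisor. For $n=2$ it is the result of \cite{CNS}. We follow the classical scheme of solving first a $d$-equation and then a $\db$-equation, and the anisotropic estimates for the first of these are modelled on \cite{BCD}. For the second we use no integral kernels. Instead we add up one weight for each polydisc, with coefficients determined by $X$, and apply an $L^2$ estimate once. The use of weighted $L^2$ methods to reach boundary estimates and $L^1$ estimates goes back to Berndtsson \cite{Be1}, \cite{Be2}.

\medskip

In corank two, a point at distance $\delta$ from the boundary may carry about $\log(1/\delta)$ maximal polydiscs of essentially different shapes. This produces an obstruction that the area of $X$ does not detect.

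\begin{thm}\label{thm2}
Let $n \ge 3$ and
\begin{equation}\label{dom}
D = \big\{ z \in \mbb C^n : |z_1|^8 + |z_1^2 z_2|^2 + |z_2|^8 + |z_3|^2 + \cdots + |z_n|^2 < 1 \big\}.
\end{equation}
This is a contractible, smoothly bounded pseudoconvex domain of finite type whose Levi corank is at most two. Let $\omega$ be a positive continuous function on $(0,\infty)$ with $\omega(t) = o(t \log(1/t))$ as $t \to 0$. Then there is a closed smooth complex hypersurface $X \subset D$ such that
\begin{enumerate}
\item[(i)] $X$ satisfies the Blaschke condition, and $\int_X \omega(\delta_D) \, dA < \infty$;
\item[(ii)] no function in $\cN(D)$ has $X$ as its zero set, whatever the multiplicities;
\item[(iii)] $X$ is a union of connected components of the zero set of a non-zero function in $\cN(D)$.
\end{enumerate}
\end{thm}

\noindent By (ii) and (iii), no condition that is inherited by smaller divisors can characterize the zeros of $\cN(D)$. In particular, the theorem of Henkin and Skoda cannot be repaired by measuring the area of $X$ with another weight or another metric. The dimension and the corank are the least possible, by Theorem \ref{thm1}. We do not decide whether $\int_X \delta_D |\log \delta_D| \, dA < \infty$ is a sufficient condition.

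\medskip

The obstruction is a form of Lindel\"of's phenomenon for entire functions of integral order \cite{Li}, and we detect it through a Fourier coefficient of $\log|F|$, in the manner of Rubel--Taylor \cite{RT}. The domain (\ref{dom}) is an unsymmetric variant of Herbort's example \cite{Her1} of logarithmic growth of the Bergman kernel. Other parts of the two-dimensional theory have recently been shown to fail on domains of finite type: the comparability of $C_D$ and $K_D$ by Edigarian \cite{Ed}, and sup-norm estimates for $\db$ by Du \cite{Du}. Those results are not used here.

\medskip

The same obstruction shows that finite type cannot be omitted from Theorem \ref{thm1}, or from the theorem of Chang--Nagel--Stein.

\begin{thm}\label{thm3}
There is a smoothly bounded pseudoconvex complete Reinhardt domain $D \subset \mbb C^2$, strongly pseudoconvex away from one circle in $\pa D$, and a union $X$ of parallel affine discs in $D$ that satisfies the Blaschke condition but is not the divisor of a function in $\cN(D)$.
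\end{thm}

\noindent The proofs of Theorems \ref{thm2} and \ref{thm3} occupy Sections \ref{obs}--\ref{two} and can be read independently of Section \ref{pos}.

\section{Proof of Theorem \ref{thm1}}\label{pos}

\noindent Only the sufficiency of (\ref{Bl}) needs proof. Throughout this section $D$ is a Levi corank one domain, and $X$ is the divisor of $F_0 \in \mathcal O(D)$ and satisfies (\ref{Bl}). We write $\norm{Y} = K_D(z,Y)$ for a vector $Y$ at $z$. The norm $\norm{\cdot}$ of a differential form is the supremum of its modulus on vectors with $\norm{Y} \le 1$. The Kobayashi ball of centre $z$ and radius $R$ is $B_D(z,R)$, the Euclidean unit ball is $\mbb B$, and the complex Hessian of a function $\psi$ is $\cL_\psi(Y)$. We put $d^c = i(\db - \pa)$, so that $dd^c = 2i\pa\db$. Whenever polydiscs with different centres are compared, the centres are close enough to lie in one patch.

\subsection{Basic properties of the polydiscs}
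Fix a small $s_0>0$ and a compactly supported smooth real vector field $N$ on $\mbb C^n$ with $N\delta \ge 0$ everywhere and $N\delta = 1$ on $\{0 \le \delta \le 2s_0\}$. Let $T_u$ be its flow. Then $T_u(D) \subset D$ for $u \ge 0$, and $T_{s_0}(\ov D)$ is a compact subset of $D$.

\begin{lem}\label{basic}
\begin{enumerate}
\item[(i)] $K^{-1}\norm{Y}_{\z,\ep} \le \norm{Y}_{\z,K\ep} \le K^{-\eta}\norm{Y}_{\z,\ep}$ for $K \ge 1$, and $\delta^{-\eta}|Y| \lesssim \norm{Y} \lesssim \delta^{-1}|Y|$.
\item[(ii)] For fixed $A \ge 1$ and $z \in Q(\z,A\ep)$, we have $\norm{Y}_{z,\ep} \approx |d\Psi_{\z,\ep}^{-1}(z)Y|$.
\item[(iii)] There is $c>0$ such that, for small $\ep$, the set $\{0 \le \delta \le c\ep\}$ is covered by polydiscs $Q(\z_i,\ep)$ with $\z_i \in \pa D$, and for each fixed $A$ the overlap of the $Q(\z_i,A\ep)$ is bounded independently of $\ep$.
\item[(iv)] If $0 < \delta(z) \le s_0$ and $0 \le u \le s_0$, then
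\[
\norm{dT_u(z)Y} \lesssim \Big(\frac{\delta(z)}{\delta(z)+u}\Big)^{\eta} \norm{Y}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from (P1) and (P4). For (ii), the map $\Psi_{\z,\ep}^{-1} \circ \Psi_{z,\ep}$ and its inverse are polynomial maps of bounded degree, and they are bounded on $\Delta^n$ by (P1) and (P3). Hence both have bounded coefficients, which gives (ii).

For (iii), choose in each patch a maximal family of disjoint polydiscs $Q(\z_i,c'\ep)$ centred on $\pa D$, with $c'$ small. A point with $\delta \le c\ep$, where $c \ll c'$, lies in $Q(\z,c'\ep)$ for its nearest boundary point $\z$. This polydisc meets some $Q(\z_i,c'\ep)$ and so lies in $Q(\z_i,\ep)$ by (P3). If $z \in Q(\z_i,A\ep)$, then $Q(\z_i,c'\ep)$ lies in $Q(z,CA\ep)$ and has comparable volume. This bounds the overlap.

For (iv), let $y = T_u z$ and $\ep = \delta(y) = \delta(z)+u$. Since $|y-z| \lesssim \ep$, part (ii) applies to $y$ and $z$. Moreover $d\Phi^z(y)\, dT_u(z) = d\Phi^z(z) + O(\ep)$, and all the radii of $Q(z,\ep)$ are $\gtrsim \ep$. Therefore
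\[
\norm{dT_u(z)Y} \approx \big| d\Psi_{z,\ep}^{-1}(y)\, dT_u(z) Y \big| \lesssim \norm{Y}_{z,\ep} + |Y|,
\]
and (i) finishes the proof.
\end{proof}

\subsection{A $\db$-estimate with boundary weights}
For $0<t \le s_0$ let
\[
k_t = 1 + \frac{t}{(t+\delta)^2}, \qquad d\mu_t = k_t \, dV, \qquad d\mu = \frac{dV}{\delta}.
\]
Then $\mu_t \lesssim \mu$ uniformly in $t$. Let $g \ge 0$ be subharmonic on $D$ and $I(s) = \int_{\{\delta = s\}} g \, d\sigma$. The Poisson kernel of $\{\delta > s'\}$ is $\lesssim (\delta(z)-s')|z-\z|^{-2n}$ uniformly in $s' \le s_0$ (see \cite{St}, Chapter I), so $I(s) \lesssim I(s')$ for $0< s' \le s \le s_0$. Since $k_{t'} \approx 1/t'$ on $\{\delta < t'\}$, averaging over $s' \in (0,t')$ gives
\begin{equation}\label{mono}
\int_{\{\delta = t\}} g \, d\sigma + \int_D g \, d\mu_t \lesssim \int_D g \, d\mu_{t'}, \qquad 0<t' \le t \le s_0.
\end{equation}

We use the twisted form of H\"ormander's theorem (\cite{De}, Proposition 3.1). Let $\phi$ be smooth on $D$ and let $E, A$ be smooth bounded positive functions such that the Hermitian form $H = E\cL_\phi - \cL_E - A^{-1}|\pa E|^2$ is positive definite. Then for every $\db$-closed $(0,1)$-form $f$ there is $u$ with $\db u = f$ and
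\begin{equation}\label{twist}
\int_D \frac{|u|^2}{E+A} e^{-\phi} \, dV \le 2\int_D |f|_H^2 \, e^{-\phi} \, dV,
\end{equation}
provided the right side is finite. Here $|f|_H$ is the least number such that $|f(\ov Y)|^2 \le |f|_H^2 H(Y)$ for all $Y$. We write $|f|_\psi$ when $H = \cL_\psi$.

\begin{lem}\label{dbar}
Let $\psi$ be smooth and plurisubharmonic on $D$, let $f$ be a $\db$-closed $(0,1)$-form and let $0<t \le s_0$. There is a solution of $\db u = f$ with
\[
\int_D |u|^2 e^{-\psi} \, d\mu_t \lesssim \int_D |f|_\psi^2 \, e^{-\psi} \, d\mu
\]
whenever the right side is finite. The constant does not depend on $t$, $\psi$ or $f$.
\end{lem}

\begin{proof}
We first note that for some $\gamma \in (0,1)$ there is a bounded smooth $\lambda$ on $D$ with $\cL_\lambda(Y) \ge \delta^{-\gamma}|Y|^2$. By Catlin's theorem (\cite{Ca1}, Theorem 9.2), each boundary point has a neighbourhood $U$ and smooth plurisubharmonic functions $\lambda^U_\ep$ on $U \cap D$ with $|\lambda_\ep^U| \le 1$, whose Hessians are $\gtrsim \ep^{-2\gamma}|Y|^2$ where $\delta<\ep$. If $\chi_U$ is a cut-off function in $U$, the Hessian of $\chi_U^2 \exp \lambda^U_\ep$ is at least $e^{-1}\chi_U^2 \cL_{\lambda_\ep^U} - C|Y|^2$, by the Cauchy--Schwarz inequality. So a finite sum $\lambda_\ep = \sum \chi_U^2 \exp\lambda_\ep^U + C|z|^2$ is plurisubharmonic, is bounded uniformly in $\ep$, and has Hessian $\gtrsim \ep^{-2\gamma}|Y|^2$ on $\{\delta<\ep\}$. We obtain $\lambda$ by applying Richberg's smoothing theorem \cite{Ri} to a large multiple of $|z|^2 + \sum_{i \ge i_0} 2^{-i\gamma}\lambda_{2^{-i}}$.

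Pseudoconvexity gives, on all of $D$,
\[
\cL_r(Y) \ge -C\big(\delta|Y|^2 + |Y||\pa\delta(Y)|\big) \ge -C_1\big(\delta^{1-\gamma}|Y|^2 + \delta^{\gamma-1}|\pa\delta(Y)|^2\big).
\]
Let $C_2 = (C_1+1)/\gamma$ and $E = \chi(\delta)$, where
\[
\chi(s) = \int_0^s e^{-C_2x^\gamma}\Big(1 + \frac{t}{t+x}\Big) dx.
\]
On the range of $\delta$ we have $\chi' \approx 1$, so $E \approx \delta$. Also $-\chi''(s) = (C_1+1)s^{\gamma-1}\chi'(s) + e^{-C_2 s^\gamma} t/(t+s)^2$. Hence
\[
-\cL_E(Y) = \chi'\cL_r(Y) - \chi''|\pa\delta(Y)|^2 \ge -C\delta^{1-\gamma}|Y|^2 + c\, k_t |\pa E(Y)|^2,
\]
with $c$ and $C$ independent of $t$. Take $A = 1/(c k_t)$ and $\phi = \psi + C_3\lambda$ with $C_3$ large. Then $H$ is positive definite and $H \ge E\cL_\psi$. As $E + A \lesssim 1/k_t$ and $\lambda$ is bounded, (\ref{twist}) gives the lemma.
\end{proof}

\subsection{Charts and plurisubharmonic weights}
Put $\Psi_\z = \Psi_{\z,\delta(\z)}$ if $\delta(\z) \le s_0$, and $\Psi_\z(w) = \z+w$ otherwise.

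\begin{lem}\label{weight}
There is $c_0>0$ such that for every $\z \in D$ the following hold, with $W_\z = \Psi_\z(c_0\mbb B)$ and uniform constants.
\begin{enumerate}
\item[(i)] $\delta \approx \delta(\z)$ on $W_\z$, and $\norm{d\Psi_\z(w)Y} \approx |Y|$ for $|w|<c_0$.
\item[(ii)] There is a finite sum $G_\z$ of squared moduli of holomorphic functions on $D$ such that $G_\z \gtrsim 1$ and $\cL_{\log G_\z}(Y) \gtrsim \norm{Y}^2$ on $W_\z$, while
\[
\int_D G_\z \, d\mu_t \lesssim \mu(W_\z), \qquad 0<t \le s_0.
\]
\end{enumerate}
\end{lem}

\begin{proof}
By (P2), $\delta \circ \Psi_\z \approx \delta(\z)$ on a ball of fixed radius. The differentials at $\z$ of holomorphic maps $D \to \Delta$ that vanish at $\z$ form a balanced convex set with support function $C_D(\z,\cdot)$. So (P4) provides a uniformly bounded holomorphic map $g : D \to \mbb C^n$ with $g(\z) = 0$ and $d(g \circ \Psi_\z)(0) = \mathrm{Id}$. If $\delta(\z)>s_0$, take $g(z) = z-\z$. By the Cauchy estimates, $d(g \circ \Psi_\z)$ is within $1/2$ of the identity on a fixed ball $c_1\mbb B$. Part (i) now follows, for small $c_1$, because $\Psi_\z$ and $g$ decrease the Kobayashi metric.

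Let $\chi$ be a fixed cut-off function in $c_1\mbb B$, equal to one near the origin, and regard it as a function on $D$ by means of $\Psi_\z$. Let $b_\z = \mu(\Psi_\z(c_1\mbb B))$. Apply Lemma \ref{dbar} to $f = \db\chi$ and $\psi = |g|^2 + n\log(|g|^2+s)$, where $s>0$. On the support of $f$, both $|f|_\psi$ and $e^{-\psi}$ are bounded independently of $s$. A weak limit as $s \to 0$ gives a solution $u$ with
\[
\int_D |u|^2 |g|^{-2n} \, d\mu_t \lesssim b_\z .
\]
Near $\z$ the function $u$ is holomorphic, so $u(\z) = 0$. Thus $h_t = \chi - u$ is holomorphic, $h_t(\z) = 1$ and $\int |h_t|^2 d\mu_t \lesssim b_\z$. Let $h$ be a locally uniform limit of the $h_t$ along a sequence $t \to 0$. By (\ref{mono}) and Fatou's lemma, $\int |h|^2 d\mu_t \lesssim b_\z$ for all $t \le s_0$.

Taking $t = \min(\delta(\z),s_0)$ shows that the mean of $|h \circ \Psi_\z|^2$ over $c_1\mbb B$ is bounded. Hence $|h \circ \Psi_\z| \ge 1/2$ on a smaller fixed ball $c_0\mbb B$. The function $G_\z = |h|^2(1+|g|^2)$ has the required properties, since $b_\z \approx \mu(W_\z)$.
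\end{proof}

The Kobayashi distance is the integrated form of $K_D$. So by (i) there is $\rho_0>0$ such that $B_D(\z,\rho_0) \subset W_\z$ and $\Psi_\z^{-1}$ is uniformly bi-Lipschitz on this ball. It carries $\mu$ to a measure comparable to a constant multiple of Lebesgue measure. Moving along curves in steps of fixed length, we get two consequences for any fixed $0<R'<R$. A Kobayashi ball of radius $R$ is covered by a bounded number of balls of radius $R'$, and $\mu(B_D(\z,R)) \approx \mu(B_D(\z,R'))$.

Fix $\rho<c_0/4$, and $\rho_1>0$ such that $B_D(\z,\rho_1) \subset \Psi_\z(\frac{\rho}{2}\mbb B)$ for all $\z$. Let $\{\z_j\}$ be a maximal $\rho_1$-separated subset of $D$ and put
\[
\Psi_j = \Psi_{\z_j}, \qquad V_j = \Psi_j(\rho\mbb B), \qquad G_j = G_{\z_j}.
\]
The sets $\Psi_j(\frac{\rho}{2}\mbb B)$ cover $D$. For each fixed $R$,
\begin{equation}\label{overlap}
\text{the balls } B_D(\z_j,R) \text{ have bounded overlap and } \mu(B_D(\z_j,R)) \approx \mu(V_j).
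\end{equation}
By the Cauchy estimates for the transition maps, there is a partition of unity $\{\chi_j\}$ with $\chi_j \in C_c^\infty(V_j)$ whose derivatives up to order two are uniformly bounded in the coordinates of each $V_k$.

\subsection{The Blaschke condition in the Kobayashi metric}
At a regular point of the support of $X$, let $\nu$ be a $(1,0)$-form of Euclidean length one that annihilates the tangent space. By the Poincar\'e--Lelong formula, the complex Hessian of $\log|F_0|$ is the measure $\frac{\pi}{2}|\nu(Y)|^2 dA$.

\begin{prop}\label{mall}
$\displaystyle \int_X \norm{\nu}^2 \, \frac{dA}{\delta} < \infty$.
\end{prop}

\begin{proof}
We begin with Malliavin's estimate \cite{Ma}. Let $q$ be a smooth function that vanishes on $(-\infty,s]$, with $0 \le q'' \le 1$ and $q'' = 1$ on $[2s,\infty)$. Then $\int_X dd^c q(\delta) \wedge (dd^c|z|^2)^{n-2} = 0$. As $0 \le q'(\delta) \le \delta$, this gives $\int_X q''(\delta)|\nu \wedge \pa r|^2 dA \lesssim \int_X \delta \, dA$. Letting $s \to 0$, we obtain
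\begin{equation}\label{b}
\int_X b^2 \, \frac{dA}{\delta} < \infty, \qquad \text{where } b = \delta + \delta^{1/2}|\nu \wedge \pa r|.
\end{equation}

Let $K = 2^k$ be a large number to be chosen. Constants that depend on it are written $C_K$. Take $\z \in \pa D$ and a small $\ep$, use the coordinates $w$ given by $\Psi = \Psi_{\z,\ep}$, and put $\nu_l = \nu(\pa\Psi/\pa w_l)$. Consider the box
\[
\Pi = \{ |w_1|, \ldots, |w_{n-1}|, |\Im w_n| \le 2, \ |\Re w_n| \le C_0 \}.
\]
By (P2) we may fix $C_0 \ge 1$ so that $\delta/\ep \notin [0,2]$ on the faces $|\Re w_n| = C_0$. Also, $-3 \le \pa(\delta/\ep)/\pa \Re w_n \le -1$ on $\Pi$, and $\Psi(\Pi) \subset Q(\z,A\ep)$ for a fixed $A$.

We need three pointwise bounds on $\Psi(\Pi) \cap \{\ep/2K \le \delta \le 2\ep\}$. For $l \ge 2$, the vector $Y = \pa\Psi/\pa w_l$ has $|Y| \lesssim \ep^{1/2}$ by (P1) and $|\pa r(Y)| \lesssim \ep$ by (P2). Since $|\nu(Y)| \lesssim |\nu \wedge \pa r||Y| + |\pa r(Y)|$,
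\begin{equation}\label{n1}
|\nu_l| \le C_K b, \qquad l \ge 2.
\end{equation}
Parts (i) and (ii) of Lemma \ref{basic} give the other two:
\begin{equation}\label{n2}
|\nu_1| \lesssim \frac{\ep}{\delta}\norm{\nu}, \qquad \norm{\nu} \lesssim \Big(\frac{\delta}{\ep}\Big)^\eta \sum_{l=1}^n |\nu_l|.
\end{equation}

The function $v = \log|F_0 \circ \Psi|$ satisfies $\pa_{w_n} v_{w_1 \ov w_1} = \pa_{w_1} v_{w_n \ov w_1}$. Since $\Psi$ has constant Jacobian, this means that
\begin{equation}\label{stokes}
\int_X \frac{\pa g}{\pa w_n} |\nu_1|^2 \, dA = \int_X \frac{\pa g}{\pa w_1} \nu_n \ov\nu_1 \, dA
\end{equation}
for all $g \in C_c^\infty(D)$. Take $g = \chi(w_1, \ldots, w_{n-1}, \Im w_n)\, \kappa(\delta/\ep)$ on $\Pi$ and $g = 0$ elsewhere. Here $\chi \ge 0$ is a fixed cut-off function that equals one where all its arguments have modulus at most one, and is supported where they have modulus less than two. The function $\kappa$ is supported in $[1/2K,2]$ and satisfies
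\[
\kappa' \ge 0 \text{ on } (0,1], \qquad \kappa' \gtrsim K \text{ on } [1/K,2/K], \qquad |\kappa'| \lesssim 1 \text{ on } [1,2].
\]
Write $X[s,s'] = X \cap \{s \le \delta \le s'\}$, $Q = Q(\z,\ep)$ and $Q^* = Q(\z,A\ep)$. The real part of (\ref{stokes}) yields
\[
K \int_{Q \cap X[\ep/K,2\ep/K]} |\nu_1|^2 dA \lesssim \int_{\Psi(\Pi) \cap X[\ep,2\ep]} |\nu_1|^2 dA + C_K \int_{\Psi(\Pi) \cap X[\ep/2K,2\ep]} |\nu_1||\nu_n| \, dA.
\]
Divide by $\ep$ and insert (\ref{n1}) and (\ref{n2}). This gives
\begin{multline*}
\int_{Q \cap X[\ep/K,2\ep/K]} \norm{\nu}^2 \frac{dA}{\delta} \le CK^{-2\eta}\int_{Q^* \cap X[\ep,2\ep]} \norm{\nu}^2 \frac{dA}{\delta} \\ + C_K \int_{Q^* \cap X[\ep/2K,2\ep]} \big(\norm{\nu} b + b^2\big) \frac{dA}{\delta}.
\end{multline*}

Now sum over the cover in Lemma \ref{basic}(iii). Fix $K \ge 2/c$ so large that the resulting coefficient of the first term is at most $1/2$. Let $e_i$ be the integral of $\norm{\nu}^2 dA/\delta$ over $X[2^{-i},2^{1-i}]$. By the arithmetic--geometric mean inequality and (\ref{b}), for all $i \ge i_0$,
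\[
e_{i+k} \le \frac12 e_i + \frac{1}{16(k+2)} \sum_{j=i}^{i+k+1} e_j + \beta_i, \qquad \text{with } \sum_i \beta_i < \infty.
\]
Hence $S_I = \sum_{i_0 \le i \le I} e_i$ satisfies $S_I \le C + S_{I+1}/8$, with $C$ independent of $I$. On the other hand, $\norm{\nu} \lesssim 1$ and (\ref{Bl}) give $S_I \lesssim 4^I$. Iterating the former inequality, we conclude that $S_I \le 8C/7$ for all $I$.
\end{proof}

\subsection{Local potentials and the $d$-equation}
We use the following standard fact. If $v$ is plurisubharmonic near $4\rho\ov{\mbb B}$, there is a pluriharmonic $p$ on $3\rho\mbb B$ such that $\norm{v-p}_{L^1(3\rho\mbb B)}$ is at most a constant times the mass of the Laplacian of $v$ on $4\rho\mbb B$. Indeed, subtract from $v$ the Newtonian potential of this measure. The remainder is harmonic. By positivity its complex Hessian is controlled by the mass as a distribution, and hence in every $C^l$ norm on a smaller ball. The $dd^c$-lemma with interior estimates then gives $p$.

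\begin{lem}\label{prim}
There are a real function $v_0 \in L^1(\mu)$ and a smooth real $1$-form $\xi$ on $D$ such that $\log|F_0| - v_0$ is smooth,
\[
dd^c(\log|F_0| - v_0) = d\xi, \qquad \text{and} \qquad \sum_j \mu(V_j) \sup_{V_j}\norm{\xi} < \infty.
\]
\end{lem}

\begin{proof}
Let $M_j$ be the mass of the Laplacian of $\log|F_0 \circ \Psi_j|$ on $4\rho\mbb B$. By Lemma \ref{weight}(i),
\[
M_j \lesssim \frac{1}{{\rm vol}(V_j)} \int_{X \cap W_{\z_j}} \norm{\nu}^2 \, dA.
\]
So Proposition \ref{mall} and (\ref{overlap}) give $\sum M_j \mu(V_j) < \infty$. Choose $p_j$ pluriharmonic on $\Psi_j(3\rho\mbb B)$ such that the mean of $\big|\log|F_0| - p_j\big|$ over this set is $\lesssim M_j$. Put
\[
\phi = \sum_j \chi_j p_j, \qquad v_0 = \log|F_0| - \phi, \qquad \theta = dd^c\phi.
\]
Then $v_0 \in L^1(\mu)$. If $z \in V_j \cap V_k$, the function $p_k - p_j$ is pluriharmonic on a Kobayashi ball of fixed radius about $z$, and its mean modulus there is $\lesssim M_j + M_k$. Its derivatives at $z$ in the chart obey the same bound. Since $\theta = dd^c \sum_k \chi_k(p_k - p_j)$ on $V_j$, it follows that
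\begin{equation}\label{theta}
\norm{\theta} \lesssim \sum_k M_k \mathbf 1_{V_k}.
\end{equation}

By the homotopy formula, $\theta = d\xi$ with
\[
\xi = T_{s_0}^* d^c\phi - \int_0^{s_0} T_u^*(\iota_N \theta) \, du.
\]
The first term is smooth on $\ov D$, so its norm is $O(\delta^\eta)$ by Lemma \ref{basic}(i). All but finitely many $V_j$ lie in $\{\delta \le s_0\}$, and it suffices to consider these. By Lemma \ref{basic}(iv), the sets $T_u(V_j)$ have bounded Kobayashi diameter. So for a suitable fixed $R$, the function $M = \sum_k M_k \mathbf 1_{B_D(\z_k,R)}$ satisfies $\norm{\theta(T_u z')} \lesssim M(T_u z)$ for all $z, z' \in V_j$, by (\ref{theta}). Also $M \in L^1(\mu)$, by (\ref{overlap}). Using Lemma \ref{basic}(iv) again and $\norm{N} \lesssim 1/\delta$, we get for every $z \in V_j$
\[
\sup_{V_j}\norm{\xi} \lesssim \delta(z)^\eta + \int_0^{s_0} \frac{\delta(z)^\eta}{(\delta(z)+u)^{1+\eta}} M(T_u z) \, du.
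\]
Integrate this over $V_j$ against $\mu$ and sum over $j$. The first term has a finite integral. In the second, substitute $y = T_u z$, for which the Jacobian is $\approx 1$ and $\delta(z) = \delta(y) - u$. The result is at most a constant times
\[
\int_D \frac{M(y)}{\delta(y)^{1+\eta}} \int_0^{\delta(y)} (\delta(y)-u)^{\eta-1} \, du \, dV(y) = \frac{1}{\eta}\int_D M \, d\mu < \infty. \qedhere
\]
\end{proof}

\subsection{Construction of the Nevanlinna function}
Let $f$ be the $(0,1)$-part of $\xi$. It is $\db$-closed, because $d\xi$ has type $(1,1)$. Put $\gamma_j = \sup_{V_j}\norm{\xi}$ and
\[
G = 1 + \sum_j \gamma_j G_j.
\]
By Lemmas \ref{weight} and \ref{prim}, $\int G \, d\mu_t$ is bounded independently of $t$. Being an integrable sum of squared moduli of holomorphic functions, $G$ is smooth and $\log G$ is plurisubharmonic. The expression $G\cL_{\log G} = \cL_G - |\pa G|^2/G$ is superadditive in $G$, by the Cauchy--Schwarz inequality. Therefore
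\[
G\cL_{\log G}(Y) \ge \gamma_j G_j \cL_{\log G_j}(Y) \gtrsim \gamma_j \norm{Y}^2 \qquad \text{on } V_j.
\]
Since $\norm{f} \le \gamma_j$ on $V_j$, we have $|f|^2_{\log G}/G \lesssim \gamma_j$ there. Lemma \ref{dbar} with $\psi = \log G$ now gives solutions of $\db u_t = f$ such that
\[
\Big(\int_D |u_t| \, d\mu_t\Big)^2 \le \int_D G \, d\mu_t \int_D \frac{|u_t|^2}{G} \, d\mu_t \lesssim \sum_j \gamma_j\mu(V_j) < \infty,
\]
uniformly in $t$.

We have $d\xi = \pa f + \db \ov f = dd^c \Im u_t$. Hence $v_t = v_0 + \Im u_t$ has the form $\log|F_0| - p^t$ with $p^t$ pluriharmonic, and $\int|v_t| \, d\mu_t$ is bounded. As $d\mu_t \ge dV$, the $p^t$ are bounded in $L^1_{\rm loc}$. Along a sequence $t \to 0$ they converge locally uniformly to a pluriharmonic function $p$. Applying (\ref{mono}) to $v_t^+$ and passing to the limit, we find that
\begin{equation}\label{final}
\sup_{0<s \le s_0}\int_{\{\delta = s\}} \big(\log|F_0| - p\big)^+ \, d\sigma < \infty.
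\end{equation}

It remains to remove the periods of $d^c p$. The real closed form $\vartheta = T_{s_0}^* d^c p$ is smooth on $\ov D$ and cohomologous to $d^c p$. By Kohn's theorem \cite{Ko}, its $(0,1)$-part, being $\db$-closed and smooth on $\ov D$, equals $\db u$ for some $u \in C^\infty(\ov D)$. Then $\vartheta = d\Re u + d^c \Im u$. So $d^c(p - \Im u)$ is exact, and $p - \Im u = \Re g$ for some $g \in \mathcal O(D)$. The function $F = F_0 e^{-g}$ has divisor $X$, and it belongs to $\cN(D)$ by (\ref{final}), since $\Im u$ is bounded. \qed

\section{An obstruction on Reinhardt domains}\label{obs}

\noindent Write $z = ({}'z,z_n)$. In this section $D = \{r<0\}$ is a smoothly bounded domain with defining function $r = |z_n|^2 + P({}'z) - 1$, where $P$ is smooth and plurisubharmonic, vanishes at the origin, and is a non-decreasing function of each of $|z_1|, \ldots, |z_{n-1}|$. For small $t \ge 0$, define a measure $\sigma_t$ on $\{\delta = t\}$ by
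\[
\int g \, d\sigma_t = \int_{\{P<1-t\}} \frac{1}{2\pi}\int_0^{2\pi} g\big({}'z, (1-t-P({}'z))^{1/2} e^{i\theta}\big) \, d\theta \, dV({}'z).
\]
It is a constant multiple of $d\sigma/|\nabla r|$, so it can be used in the definition of $\cN(D)$. It is invariant under the action of the torus $\mbb T^n$. For a non-constant monomial $a = cz^\al$ put
\[
B(a) = \int \log(1+|a|^2) \, d\sigma_0, \qquad \Lambda_t(a) = \min\Big\{ \int_{\{|a| \le 1\}} |a| \, d\sigma_t, \ \int_{\{|a| \ge 2\}} |a| \, d\sigma_t \Big\}.
\]
The first quantity bounds the Blaschke integral of $\{a = 1\}$ from above. The second will bound the Nevanlinna integral of a defining function from below.

\begin{lem}\label{green}
If $|\lambda| = 1$, then $\int_{D \cap \{\lambda a = 1\}} \delta_D \, dA \lesssim B(a)$, with a constant depending only on $D$.
\end{lem}

\begin{proof}
Here $\Delta$ denotes the Laplacian. We have $2\pi\int_{D \cap \{\lambda a = 1\}} \delta \, dA = \int_D \delta \, \Delta\log|1-\lambda a|$. Since $\delta$ is invariant under $\mbb T^n$, we may replace $\log|1-\lambda a|$ by its average over $\mbb T^n$, which is $\log^+|a|$. By Green's formula the integral equals
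\[
\int_{\pa D} \log^+|a| \, |\nabla r| \, d\sigma - \int_D \log^+|a| \, \Delta r \, dV,
\]
and $\Delta r \ge 0$.
\end{proof}

Let $a_j = c_j z^{\al_j}$ be non-constant monomials and $N_j$ positive integers. For each $j$ choose distinct numbers $\lambda_{j1}, \ldots, \lambda_{jN_j}$ of modulus one and with real part at least $1/2$. Let
\[
X_{jl} = \{z \in D : \lambda_{jl}\, a_j(z) = 1\}.
\]
Each $X_{jl}$ is smooth and $1-\lambda_{jl}a_j$ vanishes simply on it, because $da_j \ne 0$ where $a_j \ne 0$.

\begin{prop}\label{crit}
Suppose that
\begin{enumerate}
\item[(a)] no $\al_j$ is an integer multiple of another $\al_i$;
\item[(b)] $\sum N_j|a_j|$ converges locally uniformly on $D$, and $\sum N_j B(a_j) < \infty$;
\item[(c)] $N_j \Lambda_{t_j}(a_j) \to \infty$ for some positive numbers $t_j \to 0$.
\end{enumerate}
Then $X = \sum X_{jl}$ satisfies the Blaschke condition, and no divisor $\sum k_{jl}X_{jl}$ with integers $k_{jl} \ge 1$ is the divisor of a function in $\cN(D)$. On the other hand, $\prod_{j,l}(1-\lambda_{jl}^2 a_j^2)$ belongs to $\cN(D)$.
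\end{prop}

\begin{proof}
By (b) the family $\{X_{jl}\}$ is locally finite, and by Lemma \ref{green} the Blaschke condition holds. The product converges locally uniformly, and the logarithm of its modulus is at most $\sum N_j\log(1+|a_j|^2)$. The integral of this sum against $\sigma_t$ is largest at $t=0$, where it is finite. So the product belongs to $\cN(D)$.

Now let $F \in \mathcal O(D)$ have divisor $\sum k_{jl}X_{jl}$, and normalize it by $F(0) = 1$. Put
\[
q_j(x) = \prod_l (1-\lambda_{jl}x)^{k_{jl}}, \qquad S_j = \sum_l k_{jl}\lambda_{jl}.
\]
Then $|S_j| \ge N_j/2$. Fix $j$, and let $\kappa_j a_j$ be the term with exponent $\al_j$ in the Taylor series of $\log F - \log q_j(a_j)$ at the origin.

Let $z \in D$. The closed polydisc with radii $|z_1|, \ldots, |z_n|$ lies in $D$. On a slightly larger polydisc we can write
\[
F = e^g \prod_{i \le J} q_i(a_i),
\]
with $J \ge j$ finite, $g$ holomorphic and $g(0) = 0$. By (a), the term with exponent $\al_j$ in $g$ is $\kappa_j a_j$, whatever $z$ and $J$ are.

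We compute the Fourier coefficient of index $\al_j$ of the function $\z \mapsto \log|F(\z z)|$ on $\mbb T^n$, where $\z z = (\z_1z_1, \ldots, \z_nz_n)$. The term $\Re g$ contributes $\kappa_j a_j(z)/2$. The factors with $i \ne j$ are functions of $\z^{\al_i}$, so by (a) they contribute nothing. For $x \in \mbb C$, the coefficient of $e^{i\theta}$ in $\log|1-xe^{i\theta}|$ is $-x/(2\max(1,|x|^2))$. Therefore, with $d\z$ the normalized Haar measure,
\begin{equation}\label{fourier}
\int_{\mbb T^n} \log|F(\z z)| \, \ov\z^{\al_j} \, d\z = \frac{a_j(z)}{2}\Big(\kappa_j - \frac{S_j}{\max(1,|a_j(z)|^2)}\Big).
\end{equation}
The mean of $\log|F(\z z)|$ is at least $\log|F(0)| = 0$. So the mean of its modulus is at most twice the mean of its positive part, and
\begin{equation}\label{low}
\int_{\mbb T^n} \log^+|F(\z z)| \, d\z \ge \frac{|a_j(z)|}{4}\Big|\kappa_j - \frac{S_j}{\max(1,|a_j(z)|^2)}\Big|.
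\end{equation}

There are two cases. If $|\kappa_j - S_j| \ge |S_j|/2$, the right side of (\ref{low}) is at least $|S_j||a_j|/8$ on $\{|a_j| \le 1\}$. Otherwise $|\kappa_j| \ge |S_j|/2$, and it is at least $|S_j||a_j|/16$ on $\{|a_j| \ge 2\}$. In either case, integration against the invariant measure $\sigma_{t_j}$ gives
\[
\int \log^+|F| \, d\sigma_{t_j} \ge \frac{N_j}{32}\Lambda_{t_j}(a_j).
\]
By (c), $F \notin \cN(D)$.
\end{proof}

\section{A domain of Levi corank two -- Proof of Theorem \ref{thm2}}

\noindent The domain (\ref{dom}) has the form considered in Section \ref{obs}. Its boundary is smooth because the radial derivative of $r$ is positive there. It is star-shaped, and it is pseudoconvex because $r$ is plurisubharmonic. Being bounded with real analytic boundary, it has finite type \cite{DF}. Since $\cL_r(Y) \ge |Y_3|^2 + \cdots + |Y_n|^2$, its Levi corank is at most two.

Put $x = |z_1|^2$, $y = |z_2|^2$ and $y_i = |z_i|^2$ for $3 \le i \le n-1$. Then
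\[
P = x^4 + x^2y + y^4 + \sum_i y_i,
\]
and on invariant functions $dV({}'z)$ acts as $\pi^{n-1} dx \, dy \prod dy_i$. For a large odd integer $R$, let
\[
m = R^{16}, \qquad a_R = R^5 z_1^2 z_n^m, \qquad \beta_R = R^5 m^{2-n}.
\]
The reason for this choice is as follows. Up to constant factors, the slice $\{P<1/m\}$ contains each of the maximal polydiscs
\begin{equation}\label{chain}
\big\{ x<s, \ y<1/(ms^2), \ y_i<1/m \big\}, \qquad R^{-6} \le s \le R^{-4}.
\end{equation}
The volume of (\ref{chain}) is proportional to $1/s$, while the size of $a_R$ on it is proportional to $s$. So all of these polydiscs contribute equally to $\int|a_R|$, whereas $B(a_R)$ is dominated by those with $s \approx R^{-5}$.

\begin{lem}\label{est}
For large $R$, $B(a_R) \lesssim \beta_R$ and $\Lambda_{1/m}(a_R) \gtrsim \beta_R\log R$.
\end{lem}

\begin{proof}
Let $s = R^5x$. On $\pa D$ we have $|a_R| = s(1-P)^{m/2} \le se^{-mP/2}$. Hence
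\[
\log(1+|a_R|^2) \lesssim \min(|a_R|^2,|a_R|^{1/2}) \le \min(s^2,s^{1/2}) \, e^{-m(x^2y + \sum y_i)/4}.
\]
Integrating over $(0,\infty)$ in $y$ and in each $y_i$, and then in $x$, we get
\[
B(a_R) \lesssim m^{2-n}\int_0^\infty \min(s^2,s^{1/2}) \frac{dx}{x^2} = \beta_R\int_0^\infty \min(s^2,s^{1/2})\frac{ds}{s^2} = 3\beta_R.
\]

For the second estimate, consider the part of $\{\delta = 1/m\}$ where
\[
R^{-6} \le x \le R^{-4}, \qquad y \le \frac{1}{mx^2}, \qquad y_i \le \frac1m.
\]
There $y \le R^{-4}$, so each of the $n$ terms of $P$ is at most $1/m$. Thus $|z_n|^2 \ge 1-(n+1)/m$, and $cR^5x \le |a_R| \le R^5x$ with $c = e^{-(n+1)}$. The integral of $|a_R|$ over the portion where $x_1 \le x \le x_2$ is therefore
\[
\gtrsim \int_{x_1}^{x_2} R^5x \cdot \frac{1}{mx^2} \cdot m^{3-n} \, dx = \beta_R\log\frac{x_2}{x_1}.
\]
For $x \in [R^{-6},R^{-5}]$ we have $|a_R| \le 1$, and for $x \in [2c^{-1}R^{-5},R^{-4}]$ we have $|a_R| \ge 2$. For both intervals $\log(x_2/x_1) \approx \log R$.
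\end{proof}

Next we examine $Z = D \cap \{\lambda a_R = 1\}$, where $|\lambda| = 1$. On $Z$ we have $x \ge R^{-5}$ and $|z_n|^m \ge R^{-5}$. The latter gives $P + \delta = 1-|z_n|^2 \le \ep_R$, where $\ep_R = 10(\log R)/m$. Consequently
\begin{equation}\label{where}
\delta \le \ep_R \quad \text{and} \quad R^{-5} \le |z_1|^2 \le \ep_R^{1/4} \qquad \text{on } Z.
\end{equation}

The hypersurface $Z$ is connected. Indeed, it retracts onto its intersection with $\{z_2 = \cdots = z_{n-1} = 0\}$. As $m$ is odd, the curve $\lambda R^5z_1^2z_n^m = 1$ is parametrized by $(z_1,z_n) = (c'u^{-m},u^2)$, $u \ne 0$, where $c'^2 = 1/(\lambda R^5)$. The function $|z_1|^8+|z_n|^2$ is convex in $\log|u|$, so the part of this curve in $D$ is an annulus.

Since $Z$ is a bounded piece of an algebraic hypersurface of degree $m+2$, its area is $O(m)$. We split $Z$ according to whether $\delta_D \ge m^{-2n}$ or not, and use $t\log(1/t) \le t^{1/2}$ on the second part. Lemmas \ref{green} and \ref{est} give
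\[
\int_Z \delta_D\log\frac{1}{\delta_D} \, dA \lesssim \beta_R\log m + m^{1-n} \lesssim \beta_R\log R.
\]
By (\ref{where}) and the hypothesis on $\omega$, it follows that
\begin{equation}\label{omega}
\int_Z \omega(\delta_D) \, dA \le o_R \, \beta_R\log R,
\end{equation}
where $o_R$ does not depend on $\lambda$ and tends to zero as $R \to \infty$.

\medskip

\noindent\textit{Proof of Theorem \ref{thm2}:} Choose large odd integers $R_1<R_2<\cdots$ such that $\log R_j \ge j^3$, $o_{R_j} \le j^{-3}$, and the ranges of $|z_1|^2$ in (\ref{where}) are pairwise disjoint. Put
\[
a_j = a_{R_j}, \qquad t_j = R_j^{-16}, \qquad N_j = \Big\lceil \frac{j}{\beta_{R_j}\log R_j} \Big\rceil.
\]
As $\beta_R\log R \le 1$, we have $j \le N_j\beta_{R_j}\log R_j \le 2j$.

We check the hypotheses of Proposition \ref{crit}. The exponents $(2,0,\ldots,0,R_j^{16})$ satisfy (a). The coefficient $N_jR_j^5$ is at most a fixed power of $R_j$, and $|z_n|$ is bounded away from one on compact subsets of $D$. So $\sum N_j|a_j|$ converges locally uniformly. By Lemma \ref{est},
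\[
N_jB(a_j) \lesssim j^{-2}, \qquad N_j\Lambda_{t_j}(a_j) \gtrsim j.
\]
Thus (b) and (c) hold.

The $X_{jl}$ are pairwise disjoint and form a locally finite family, so their union $X$ is a closed smooth hypersurface. It satisfies the Blaschke condition, and (\ref{omega}) gives $\int_X \omega(\delta_D) \, dA \le 2\sum j^{-2}$. This is (i). Since each $X_{jl}$ is connected, a holomorphic function with zero set $X$ has a divisor of the form $\sum k_{jl}X_{jl}$ with $k_{jl} \ge 1$. So (ii) follows from Proposition \ref{crit}. Finally, the zero set of the product in that proposition is the disjoint union of $X$ and the hypersurfaces $D \cap \{\lambda_{jl}a_j = -1\}$, which proves (iii). \qed

\section{A smooth domain in dimension two -- Proof of Theorem \ref{thm3}}\label{two}

\noindent Let $q$ be a smooth convex function on $\mbb R$ with $q(s) = s^+$ for $|s| \ge 1$ and $q''>0$ on $(-1,1)$. Then $s^+ \le q(s) \le s^+ + 1$. Let $k_0 = 0$. For $j \ge 1$, let $k_j = 4^j$ and let $m_j$ be a prime between $2^{k_j^2}$ and $2^{k_j^2+1}$. Define
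\[
\ep_0 = 1/q(0), \qquad \ep_{k_j} = m_j^{-1}, \qquad \ep_k = m_j^{-2} \ \text{ for } k_{j-1}<k<k_j,
\]
and put
\[
P(z_1) = \sum_{k \ge 0} \ep_k \, q\big(k+\log|z_1|^2\big), \qquad D = \{ |z_2|^2 + P(z_1) < 1 \}.
\]
We have $\ep_k \le 2^{-k^2}$ for $k \ge 1$, while on compact sets the derivatives of any fixed order of $q(k+\log|z_1|^2)$ grow at most exponentially in $k$. So $P$ is smooth. It vanishes at the origin, is strictly increasing in $|z_1|$, and is at least one for $|z_1| \ge 1$. It is subharmonic, and strictly so for $0<|z_1| \le 1$. Hence $D$ is a smoothly bounded pseudoconvex complete Reinhardt domain of the form considered in Section \ref{obs}, and it is strongly pseudoconvex away from the circle $\{z_1 = 0, |z_2| = 1\}$.

Let $x = |z_1|^2$ and let $j$ be large. If $x \le e^{-k_j/2}$, the terms of $P$ with $k \le k_{j-1} = k_j/4$ vanish. The remaining terms with $k \ne k_j$ add up to at most
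\[
k_j^2m_j^{-2} + \sum_{i>j} k_i(k_i+1)m_i^{-1} \le m_j^{-1}.
\]
Therefore
\begin{equation}\label{P}
\log^+(e^{k_j}x) \le m_jP \le \log^+(e^{k_j}x) + 2,
\end{equation}
where the first inequality holds for all $x$ and the second for $x \le e^{-k_j/2}$.

Let
\[
a_j = e^{k_j/4}z_2^{2m_j}, \qquad \beta_j = e^{-3k_j/4}, \qquad t_j = 1/m_j.
\]
On $\{\delta = t\}$ we have $|a_j| = e^{k_j/4}(1-t-P)^{m_j}$, which is at most $\beta_j/x$ by (\ref{P}). It follows that
\[
B(a_j) \le \pi\int_0^\infty \log\big(1+\beta_j^2/x^2\big) \, dx \lesssim \beta_j.
\]
For $t = t_j$ and $e^{-k_j} \le x \le e^{-k_j/2}$, the second inequality in (\ref{P}) shows that $m_j(t+P)^2 \le 1$, and then that $|a_j| \ge c\beta_j/x$ for an absolute constant $c>0$. In particular $|a_j| \ge 2$ for $x \in [e^{-k_j},c\beta_j/2]$, while $|a_j| \le 1$ for $x \in [\beta_j,e^{-k_j/2}]$. Integrating $c\beta_j/x$ over these two intervals gives
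\[
\Lambda_{t_j}(a_j) \gtrsim k_j\beta_j.
\]

Discard finitely many $j$ and take $N_j = \lceil 2^{-j}/\beta_j \rceil$. Then $N_jB(a_j) \lesssim 2^{-j}$ and $N_j\Lambda_{t_j}(a_j) \gtrsim 2^j$. The series $\sum N_j|a_j|$ converges locally uniformly, because $m_j/k_j \to \infty$. The exponents $(0,2m_j)$ satisfy condition (a), since the $m_j$ are distinct primes. So Proposition \ref{crit} applies. Each $X_{jl}$ is a finite union of discs $D \cap \{z_2 = {\rm const}\}$, and these discs are all distinct. This proves the theorem. \qed

\end{document}
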